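\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Div}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rd}[1]{\lfloor #1\rfloor}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{\large\textbf{Boundedness of $\epsilon$-lc Complements with Arbitrary Coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Boundedness of $\epsilon$-log canonical complements on projective varieties and on surfaces}

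\subsection{Introduction}

A \textbf{complement} enlarges the boundary of a pair, up to rounding, until a multiple of the log canonical divisor becomes trivial. The notion is due to Shokurov [Sh1, Sh2]. One would like that multiple to be bounded and the singularities to stay mild. In this paper we ask for both, with no condition on the coefficients of the boundary.

Varieties are normal and quasi-projective over $\C$. We write $(X/Z\ni z,B)$ for a pair $(X,B)$ with an $\R$-boundary, a contraction $f\colon X\to Z$ and a closed point $z\in Z$. We shrink $Z$ around $z$ freely. A pair is $\epsilon$-lc if its log discrepancy $a(E,B)$ is at least $\epsilon$ at every prime divisor $E$ over $X$, exceptional or not. We call $(X/Z\ni z,B)$ an \emph{$\epsilon$-lc Fano type pair} if it is $\epsilon$-lc, $X$ is of Fano type over $Z$, and $-(K_X+B)$ is nef over $Z$. For $\epsilon>0$ this class contains all $\epsilon$-lc weak log Fano (WLF) pairs.

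\begin{defn}[Complements]
Suppose $\rd{B}=0$. An \emph{$n$-complement} of $(X/Z\ni z,B)$ is a boundary $B^+$ such that, over a neighbourhood of $z$:
\begin{description}
\item[$\diamond$] $(X,B^+)$ is lc and $n(K_X+B^+)\sim 0$;
\item[$\diamond$] $nB^+\geq\rd{(n+1)B}$.
\end{description}
It is an \emph{$(\epsilon,n)$-complement} if $(X,B^+)$ is $\epsilon$-lc over that neighbourhood.
\end{defn}

The following two conjectures of Shokurov are recorded by Birkar in [B1].

\begin{conj}[Weak $\epsilon$-lc complements, $WC_{\delta,d,\Gamma}$]\label{weak}
Fix $d$, $\delta>0$ and a DCC set $\Gamma\subseteq[0,1]$. There are $N$ and $\epsilon>0$ such that every $\delta$-lc WLF pair of dimension $d$ with coefficients in $\Gamma$ has an $(\epsilon,n)$-complement with $n\leq N$.
\end{conj}

\begin{conj}[Strong $\epsilon$-lc complements, $SC_{\epsilon,d}$]\label{strong}
Fix $d$ and $0<\epsilon<1$. There is $N$ such that every $\epsilon$-lc WLF pair of dimension $d$ has an $(\epsilon,n)$-complement with $n\leq N$.
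\end{conj}

We leave out $\epsilon=1$ because $\PP^1$ has no $1$-lc complement.

The main theorem of [B1] is the weak conjecture for surfaces, with $\Gamma=\{0\}$ if $\dim Z=0$ and with standard coefficients if $\dim Z>0$. For a finite set $\Gamma$ of rational numbers, the weak conjecture was later proved over curves by Birkar [B4] and over surfaces by B.~Chen [C]. In [C] it was also reduced, in general, to a statement about Cartier divisors on the base. Two recent preprints of OpenAI [O1, O2] prove that statement, and with it the weak conjecture for finite rational $\Gamma$ in all dimensions. The toric case is due to Ambro [Am].

On the side of the strong conjecture, G.~Chen and Han [CH] treated curves, and surfaces whose boundary has DCC coefficients or boundedly many components. (They impose the $\epsilon$-lc condition only on divisors over $z$.) The global case with DCC coefficients is known in all dimensions, by Filipazzi--Moraga [FM] and Chen--Xue [CX].

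For arbitrary coefficients in all dimensions, Shokurov [Sh3] proved the boundedness of \emph{lc} complements, extending [B2, HLS]; see also [CHHX]. The complements he obtains need not be klt.

Our main results are the following. In each of them $I$ is an arbitrary natural number.

\begin{thm}\label{main-weak}
Fix $d$, $I$ and $\epsilon>0$. There is $N$ such that every $\epsilon$-lc Fano type pair $(X/Z\ni z,B)$ of dimension $d$ has a klt $n$-complement with $I\mid n$ and $n\leq N$.
\end{thm}

See \ref{s-flags} for the proof. A klt $n$-complement is $\frac1n$-lc. So Conjecture \ref{weak} holds in every dimension, and the DCC hypothesis can be dropped.

\begin{thm}\label{main-global}
Fix $d$, $I$ and $0<\epsilon<1$. There is $N$ such that every $\epsilon$-lc Fano type pair of dimension $d$ with $\dim Z=0$ has an $(\epsilon,n)$-complement with $I\mid n$ and $n\leq N$.
\end{thm}

See \ref{s-global} for the proof.

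\begin{thm}\label{main-surface}
Fix $I$ and $0<\epsilon<1$. There is $N$ such that every $\epsilon$-lc Fano type pair of dimension $2$ has an $(\epsilon,n)$-complement with $I\mid n$ and $n\leq N$.
\end{thm}

See \ref{s-local} for the proof. Thus Conjecture \ref{strong} holds for surfaces, and in the global case in every dimension. We do not prove it when $\dim X\geq3$ and $\dim Z>0$; see Remark \ref{open}.

About this paper:
\begin{enumerate}
\item In \ref{s-prelim} we state the results that we quote. The preprint [O2] is used only in Theorem \ref{main-weak}, and only when $\dim Z\geq3$.
\item In \ref{s-global} we treat the global case. A sequence of counterexamples is replaced by one variety whose boundary may have infinitely many components. We then round that boundary inside the class group.
\item In \ref{s-local} we treat local surfaces. Either the fibre over $z$ has boundedly many components, or it contains a long chain. In the second case one curve controls all the log discrepancies of the complement over $z$.
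\item Section 2 proves Theorem \ref{main-weak} and ends with some examples. As in [B4, C], an lc centre is removed by a Cartier divisor through it. The new difficulty is that the centres depend on the index, while the index depends on the centres. We fix the centres in advance by choosing a minimal flag of them.
\end{enumerate}

\subsection{Preliminaries}\label{s-prelim}

A \emph{$0$-pair} is a pair with $K_X+B\sim_\R0$ over $Z$. From now on $0<\epsilon<1$.

For an $\epsilon$-lc Fano type pair, $-(K_X+B)$ is semiample over $Z$. Adding general members of free linear systems, with small coefficients, turns it into an $\epsilon$-lc $0$-pair. A complement of the larger boundary is a complement of $B$. So \emph{it suffices to prove the three theorems for $0$-pairs}.

We enlarge $I$ so that $I\geq1/(1-\epsilon)$; in particular $I\geq2$. If $I\mid n$ and $\{-n\epsilon\}<\epsilon$, then
\begin{equation}\label{coeff}
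\frac1n\leq1-\epsilon\qquad\text{and}\qquad\frac{\rd{(n+1)b}}{n}\leq1-\epsilon\quad\text{for all }b\leq1-\epsilon.
\end{equation}

Let $(X,\Theta)$ be a klt $0$-pair with $X$ of Fano type over $Z$. Any set of exceptional divisors with log discrepancy less than $1$ is finite. It can be extracted on a $\Q$-factorial model, which is again of Fano type over $Z$ [BCHM, 1.4.3], [PSh, 2.8].

As in [Sh3], we use approximations of a boundary from below. Put
\[
B_{[N]}=\max_{1\leq m\leq N}\frac{\rd{mB}}{m},
\]
the maximum being taken coefficientwise. Then
\begin{equation}\label{low}
\rd{(n+1)B_{[N]}}=\rd{(n+1)B}\ \text{ if }n<N,\qquad
\frac{\rd{(n+1)B}}{n}\geq B_{[N]}\ \text{ if }N!\mid n.
\end{equation}

\begin{thm}[Birkar]\label{bab}
Fix $d$ and $\epsilon$.
\begin{enumerate}
\item[(a)] The projective Fano type varieties $X$ of dimension $d$ which carry an $\epsilon$-lc $0$-pair form a bounded family. Moreover $|-mK_X|$ is birational for some $m=m(d,\epsilon)$.
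\item[(b)] Given $r$, there is $t>0$ with the following property. Let $(X,\Gamma)$ be projective and $\epsilon$-lc of dimension $d$. Let $A$ be very ample with $A^d\leq r$, and let $D\geq0$ be $\R$-Cartier. If $A-\Gamma$ and $A-D$ are pseudo-effective, then $(X,\Gamma+tD)$ is lc.
\end{enumerate}
\end{thm}

Part (a) is [B3, Corollary 1.2], together with [B2, Theorem 1.2] applied to a $(-K_X)$-minimal model. Part (b) is [B3, Theorem 1.8].

\begin{thm}[{[FM, CX]}]\label{finite}
Given $d,q,\epsilon$, there is $m$ with the following property. Let $(X,B)$ be a projective $\epsilon$-lc $0$-pair of Fano type and of dimension $d$. Let $0\leq\Gamma\leq B$ with $q\Gamma$ integral. Then there is $\Theta\geq\Gamma$ such that $(X,\Theta)$ is $\epsilon$-lc and $m(K_X+\Theta)\sim0$.
\end{thm}

\begin{thm}[{[Sh3, Theorem 3]; see also [CHHX, Theorem 1.1]}]\label{lc}
Given $d$ and $I$, there is $N_{\rm lc}(d,I)$ such that every klt $0$-pair $(X/Z\ni z,B)$ of dimension at most $d$, with $X$ of Fano type over $Z$, has an $n$-complement with $I\mid n$ and $n\leq N_{\rm lc}(d,I)$.
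\end{thm}

\begin{thm}\label{cartier}
Given $d$ and $\epsilon$, there is $t_0\in(0,1]$ with the following property. Let $(X/Z\ni z,B)$ be an $\epsilon$-lc Fano type pair of dimension at most $d$, with $\dim Z>0$. Then, near $z$, there is an effective Cartier divisor $D$ through $z$ such that $(X,B+t_0f^*D)$ is lc.
\end{thm}

For $\dim Z\leq2$ this is [C, Corollary 1.8], which builds on [B4]. In general it is [O2, Theorem 1] and its corollary for real boundaries.

\paragraph{Sequences.}
We prove each main theorem by contradiction. So we take a sequence of pairs whose $i$-th member has no complement of the required kind with $n\leq i$. We fix a non-principal ultrafilter on the indices. ``Almost all $i$'' and limits refer to this ultrafilter. We often omit the index $i$.

Diophantine approximation enters in the way familiar from [Sh2, HLS, CH]. We need two elementary forms of it.

\begin{lem}\label{dioph}
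Let $\alpha,\beta_1,\dots,\beta_s\in\R$ and $\eta>0$. The set of positive multiples $n$ of $I$ with $\{-n\alpha\}<\eta$ and $\|n\beta_j\|<\eta$ for all $j$ is infinite and has bounded gaps.
\end{lem}

\begin{proof}
If $\alpha$ is rational, enlarge $I$ so that $I\alpha\in\Z$. Let $G\subseteq(\R/\Z)^{s+1}$ be the closed subgroup generated by $I(\alpha,\beta_1,\dots,\beta_s)$. Consider the conditions $\|n\beta_j\|<\eta$, together with $0<\{-n\alpha\}<\eta$ if $\alpha$ is irrational. They define an open subset of $G$. It is non-empty by Dirichlet's theorem, after changing the sign of $n$ if necessary. Translation by the generator is a minimal map of $G$, so the visits to this open set have bounded gaps.
\end{proof}

\begin{lem}\label{round}
For each $i$ let $d_{i,1}\geq d_{i,2}\geq\cdots$ be numbers in $[0,1)$ with sum at most $2$, and let $\eta>0$. There are $\beta_1,\dots,\beta_s\in\R$ and $\eta'>0$ with the following property. If $\|n\beta_j\|<\eta'$ for all $j$, then for almost all $i$
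\[
\sum_j\bigl(\rd{(n+1)d_{i,j}}-nd_{i,j}\bigr)<\eta
\qquad\text{and}\qquad
\bigl|\rd{(n+1)d_{i,1}}-nd_{i,1}\bigr|<\eta.
\]
\end{lem}

\begin{proof}
Let $\beta_j=\lim_id_{i,j}$, and choose $s\geq1$ with $\sum_{j>s}\beta_j<\eta/2$. The terms with $j>2(n+1)$ are non-positive, since $d_{i,j}\leq2/j$. Each term with $s<j\leq2(n+1)$ is at most $d_{i,j}$, so these terms add up to less than $\eta/2$ for almost all $i$.

Take $\eta'<\eta/2s$ smaller than all the non-zero numbers among $\beta_j$ and $1-\beta_j$, $j\leq s$. For $j\leq s$ and almost all $i$, the number $\rd{(n+1)d_{i,j}}$ is then the integer nearest to $n\beta_j$. This includes the cases $\beta_j=0$ and $\beta_j=1$. So each of the first $s$ terms has absolute value less than $\eta'$.
\end{proof}

\subsection{Global case}\label{s-global}

In this subsection varieties are projective of dimension $d\geq1$. Degrees are taken with respect to a very ample divisor.

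\begin{defn}
An \emph{$(\epsilon,\Q)$-complement} of a $\Q$-divisor $\Gamma\geq0$ is a $\Q$-divisor $\Theta\geq\Gamma$ such that $(X,\Theta)$ is an $\epsilon$-lc $0$-pair. A \emph{formal boundary} is a finite or countable sum $B=\sum b_jB_j$ of distinct prime divisors with $b_j>0$. It is \emph{admissible} if it is the coefficientwise limit of an increasing sequence of effective $\Q$-divisors which have $(\epsilon,\Q)$-complements.
\end{defn}

If $B$ is admissible, then $\sum b_j\deg B_j\leq\deg(-K_X)$. So $\rd{mB}$ and $B_{[N]}$ are ordinary divisors. If $X$ is also $\Q$-factorial, then the class $\sum b_j[B_j]\in N^1(X)_\R$ and the numbers $a(E,B)=a(E,0)-\sum b_j\ord_EB_j$ are well defined.

We recall limits of bounded sequences. The ultrapower $k$ of $\C$ is algebraically closed and isomorphic to $\C$ as a field. Subvarieties $X_i\subseteq\PP^M$ of bounded degree are fibres of one family of finite type. They define a $k$-point of its base, and hence a variety $X$ over $k$.

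In the same way, divisors $D_i$ with bounded denominators, bounded coefficients and supports of bounded degree have a limit $D$. Every $\Q$-divisor $D$ on $X$ comes from such a sequence, which we denote by $D_i$. A property which is constructible in families holds in the limit if and only if it holds for almost all $i$. For fixed $n$, this applies to the relation $n(K_X+D)\sim0$, and to such a pair being klt or $\epsilon$-lc.

\begin{lem}\label{limit}
Let $(X_i,B_i)$ be $\epsilon$-lc $0$-pairs of Fano type and of dimension $d$. Then the $X_i$ have a limit $X$ of Fano type. It carries an admissible formal boundary $B$ such that, for each $m$, we have $\rd{mB_i}\leq\rd{mB}_i$ for almost all $i$.
\end{lem}

\begin{proof}
The limit exists by Theorem \ref{bab}(a), and a multiple of $-K_X$ defines a birational map. Theorem \ref{finite} with $\Gamma=0$ gives a klt $0$-pair on $X$. So $X$ is of Fano type.

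Write $B_i=\sum_jb_{i,j}B_{i,j}$ with decreasing coefficients, and put $b_j=\lim_ib_{i,j}$. The number $\deg B_i=\deg(-K_{X_i})$ is bounded. So, whenever $b_j>0$, the divisors $B_{i,j}$ have a limit $B_j$. Put $B=\sum b_jB_j$.

Let $\Gamma\geq0$ be a $\Q$-divisor whose non-zero coefficients are strictly smaller than those of $B$. Then $\Gamma_i\leq B_i$ for almost all $i$. The complements given by Theorem \ref{finite} have a limit, which is an $(\epsilon,\Q)$-complement of $\Gamma$. Hence $B$ is admissible.

Finally, $\rd{mB_i}$ has boundedly many components, and the function $\rd{\cdot}$ is upper semicontinuous.
\end{proof}

Some of the boundary may be lost in the limit. The next lemma restores it.

\begin{lem}\label{complete}
Let $X$ be $\Q$-factorial and of Fano type, and let $B$ be admissible. There is a formal boundary $B'\geq B$ with the following properties.
\begin{enumerate}
\item[(a)] $K_X+B'\equiv0$, and $a(E,B')\geq\epsilon$ for all $E$.
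\item[(b)] Every $\Q$-divisor $\Gamma$ with $0\leq\Gamma\leq B'$ has an $(\epsilon,\Q)$-complement.
\item[(c)] There is a $\Q$-divisor $\Gamma_0$ with $0\leq\Gamma_0\leq B'$ such that
\[
a(E,\Lambda)\geq\epsilon\,a(E,\Gamma_0)
\]
for all $E$ and all $\Lambda\geq\Gamma_0$ with $K_X+\Lambda\equiv0$.
\end{enumerate}
\end{lem}

\begin{proof}
The variety $X$ is a Mori dream space [BCHM]. Let $\sigma_E$ be the asymptotic order of vanishing along a divisor $E$ over $X$. By the chamber decomposition of [HK], $\Eff(X)$ is a finite union of rational polyhedral cones on each of which all the $\sigma_E$ are linear. Each cone is generated by Cartier divisors $M_l$ with $\sigma_E(M_l)=\ord_E|M_l|$ for all $E$. In particular $\sigma_E$ is continuous on $\Eff(X)$.

We claim the following. Let $\Gamma$ be a formal boundary and $\rho\in\Eff(X)$, and suppose $\sigma_E(\rho)\leq a(E,\Gamma)-\epsilon$ for all $E$. Then there is an effective $\R$-divisor $R$ of class $\rho$ with $a(E,\Gamma+R)\geq\epsilon$ for all $E$. It is a $\Q$-divisor if $\rho$ is rational.

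Indeed, write $\rho=\sum r_lM_l$ inside one cone, and choose $p$ with all $r_l/p\leq1-\epsilon$. Put $R=\sum_l\frac{r_l}{p}(M_{l,1}+\dots+M_{l,p})$, with very general $M_{l,u}\in|M_l|$. Take a log resolution of the systems $|M_l|$ and of a finite part of $\Gamma$. On it, the crepant pullback of that finite part plus $R$ has simple normal crossings and coefficients at most $1-\epsilon$. There are only countably many finite parts, so the claim follows.

(a) Let $\Gamma^{(q)}$ increase to $B$ as in the definition of admissibility. Then $\sigma_E(-K_X-\Gamma^{(q)})\leq a(E,\Gamma^{(q)})-\epsilon$. By continuity the claim applies to $B$ and $\rho=-K_X-B$. Put $B'=B+R$.

(b) By continuity, $\sigma_E(-K_X-\Gamma)\leq\ord_E(B'-\Gamma)\leq a(E,\Gamma)-\epsilon$. Apply the claim again.

(c) By Theorem \ref{bab}(b), there is a constant $c$ such that
\[
\ord_ED\leq c\,(\deg D)\,a(E,\Gamma)
\]
for all $E$, all $D\geq0$ and all $\Q$-divisors $0\leq\Gamma\leq B'$. Choose $\Gamma_0$ with $c\deg(B'-\Gamma_0)\leq1-\epsilon$, and take $D=\Lambda-\Gamma_0$.
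\end{proof}

\begin{lem}\label{mobile}
Let $Y$ be $\Q$-factorial and of Fano type. Let $B=\sum b_jB_j$ be a formal boundary with all $b_j<1$ and $K_Y+B\equiv0$. Then there is $n$ with $I\mid n$ and $\{-n\epsilon\}<\epsilon$ such that the linear system of
\[
L=-nK_Y-\rd{(n+1)B}
\]
is non-empty and has no fixed component.
\end{lem}

\begin{proof}
\emph{Step 1: a finitely generated monoid.}
The Cox ring of $Y$ is finitely generated [BCHM]. So there are prime divisors $P_1,\dots,P_s$ such that every complete linear system is spanned by members supported on $\bigcup P_u$. Let $\mathcal M\subseteq\Cl(Y)$ be the monoid of classes whose linear system is non-empty and has no fixed component. It is the intersection, over $u$, of the monoids generated by $\{P_v\}_{v\neq u}$. By Gordan's lemma it is finitely generated. It contains every prime divisor other than the $P_u$.

Let $\sigma$ be the smallest face of the cone $\R_{\geq0}\mathcal M$ which contains $[B_j]$ for all but finitely many $j$. Let $\Sigma\subseteq\mathcal M$ consist of the elements whose numerical class is in $\sigma$, and let $G\subseteq\Cl(Y)$ be the group generated by $\Sigma$. The set $J=\{j:B_j\notin\Sigma\}$ is finite. If $B$ has finitely many components, then $\sigma$, $\Sigma$ and $G$ are zero.

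Each facet of $\sigma$ is cut out by a linear form $\lambda$ which is integral on $\Cl(Y)$ and non-negative on $\sigma$. There is a constant $c_1$ such that
\begin{equation}\label{deep}
x\in G\ \text{ and }\ \lambda(x)\geq c_1\text{ for all facets}\quad\Longrightarrow\quad x\in\Sigma.
\end{equation}
To see this, take $x\in G$ with class in $\sigma$, and write its class as a non-negative real combination of the generators of $\Sigma$. Rounding down shows that $x\in\Sigma+\mathcal E$ for a fixed finite set $\mathcal E\subseteq G$. Choose $x_0\in\Sigma$ with $x_0+\mathcal E\subseteq\Sigma$. Any $c_1\geq\max_\lambda\lambda(x_0)$ then works.

\emph{Step 2: $L$ lies in $G$.}
Let $\tau$ be the order of the torsion subgroup of $\Cl(Y)/G$, and let $\eta>0$ be small. Let $U$ be the set of $n=\tau n'$ with
\[
I\mid n',\qquad\{-n'\tau\epsilon\}<\epsilon,\qquad\|n'b_j\|<\eta\ \text{ for }j\in J.
\]
It has bounded gaps by Lemma \ref{dioph}.

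Take $n\in U$, and for $j\in J$ let $m_j$ be the integer nearest to $n'b_j$. Since $\eta$ is small, $\rd{(n+1)b_j}=\tau m_j$. The image of $-n'K_Y-\sum_Jm_jB_j$ in $(\Cl(Y)/G)_\R$ equals that of $\sum_J(n'b_j-m_j)B_j$. It is a small lattice vector, so it is zero. Multiplying by $\tau$ gives $L\in G$.

\emph{Step 3: $L$ lies deep inside $\sigma$.}
We have $L\equiv\sum_j(\{(n+1)b_j\}-b_j)B_j$. Hence
\[
\lambda(L)\geq-c_2+\sum_{j\notin J}\{(n+1)b_j\}\,\lambda(B_j),
\]
where $c_2$ does not depend on $n$. By the minimality of $\sigma$, for each facet there are infinitely many $j\notin J$ with $\lambda(B_j)\geq1$. Also $b_j\to0$. So we can choose $j_1,\dots,j_r\notin J$ such that:
\begin{description}
\item[$\diamond$] for each facet, at least $2(c_1+c_2)$ of them satisfy $\lambda(B_j)\geq1$;
\item[$\diamond$] $b_{j_{l+1}}\leq b_{j_l}/4$ for each $l$;
\item[$\diamond$] every interval of length $1/(2b_{j_1})$ in $\R_{\geq0}$ meets $U+1$.
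\end{description}
The set $\{y>0:\{yb\}\geq\frac12\}$ consists of intervals of length $1/(2b)$, repeated with period $1/b$. So each such interval for $b_{j_{l+1}}$ contains one for $b_{j_l}$. It follows that some $n\in U$ has $\{(n+1)b_{j_l}\}\geq\frac12$ for all $l$. For this $n$, \eqref{deep} gives $L\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-global}]
Apply Lemma \ref{limit} to a sequence of counterexamples. It is enough to find a multiple $n$ of $I$ and a divisor $\Lambda\geq\rd{(n+1)B}/n$ on the limit $X$ such that $(X,\Lambda)$ is $\epsilon$-lc and $n(K_X+\Lambda)\sim0$. Indeed, $\Lambda_i$ is then an $(\epsilon,n)$-complement of $(X_i,B_i)$ for almost all $i$.

Replace $X$ by a small $\Q$-factorialisation, and take $B'$ and $\Gamma_0$ from Lemma \ref{complete}. Let $Y\to X$ extract the exceptional divisors $E$ with $a(E,\Gamma_0)<1$. By \ref{complete}(b) we can take $Y$ to be $\Q$-factorial and of Fano type. The crepant pullback $B_Y$ of $B'$ is a formal boundary with coefficients at most $1-\epsilon$.

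Apply Lemma \ref{mobile} to $(Y,B_Y)$. For a general $M\in|L|$ put
\[
\Lambda_Y=\frac1n\bigl(\rd{(n+1)B_Y}+M\bigr),
\]
and let $\Lambda$ be its pushdown to $X$. The divisor $M$ is reduced and has no component in common with $\rd{(n+1)B_Y}$. So by \eqref{coeff}, $a(E,\Lambda)\geq\epsilon$ for every divisor $E$ on $Y$.

We may have enlarged $I$ so that $I\Gamma_0$ is integral. Then $\Lambda\geq\Gamma_0$. Every $E$ exceptional over $Y$ has $a(E,\Gamma_0)\geq1$, so $a(E,\Lambda)\geq\epsilon$ by \ref{complete}(c).
\end{proof}

In Section 2 the index will be chosen by Theorem \ref{lc}, not by us. There we need the following variant.

\begin{cor}\label{horizontal}
Let $(X_i,B_i)$ be as in Lemma \ref{limit}. There is $q$ with the following property. For every $N$ and almost all $i$, there is a klt $0$-pair $(X_i,\Theta_i)$ with $\Theta_i\geq(B_i)_{[N]}$, all of whose $n$-complements with $q\mid n$ and $n<N$ are klt.
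\end{cor}

\begin{proof}
Take $B$, $B'$ and $\Gamma_0$ as above, and choose $q$ so that $q\Gamma_0$ is integral. By \ref{complete}(b), the divisor $\max(\Gamma_0,B_{[N]})$ has an $(\epsilon,\Q)$-complement $\Theta$. It gives the $\Theta_i$. If almost all $(X_i,\Theta_i)$ had a non-klt $n$-complement with $q\mid n$ and $n<N$, then the limit of these complements would contradict \ref{complete}(c).
\end{proof}

\subsection{Local case on surfaces}\label{s-local}

Here $(X/Z\ni z,B)$ is an $\epsilon$-lc $0$-pair of Fano type with $\dim X=2$ and $\dim Z>0$. Either $f$ is birational and $Z$ has rational singularities, or the general fibre of $f$ is $\PP^1$. We treat the two cases together.

A \emph{model} is a smooth surface $V$, projective over $Z$, which agrees with $X$ outside the fibre over $z$. A curve on $V$ is \emph{compact} if it maps to $z$. The compact curves form a tree of smooth rational curves with simple normal crossings. A divisor of non-negative degree on all of them is free over a neighbourhood of $z$ [L, Theorem 12.1].

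If $V$ has a compact curve, then $\mathfrak m_z\OO_V=\OO_V(-H_V)$ for a divisor $H_V=\sum h_CC$ (see [Ar, Theorem 4] for the birational case). This divisor is compatible with pullback. For a compact curve $C$ we put
\[
w_C=-C^2,\qquad\mu_C=-H_V\cdot C\geq0.
\]

A \emph{$0$-divisor} is an $\R$-divisor $\Gamma$ on a model such that $K_V+\Gamma\sim_\R0$ over $Z$ and the non-compact part of $\Gamma$ is effective. We transform it crepantly to all other models. Writing $a_C=a(C,\Gamma)$, adjunction on a compact curve gives
\begin{equation}\label{adj}
\bigl(\Gamma-(1-a_C)C\bigr)\cdot C=2-w_Ca_C.
\end{equation}

The next two lemmas are versions of the convexity of log discrepancies along chains, which is used in [A, B1, CH].

\begin{lem}\label{convex}
Let $\Gamma$ be a $0$-divisor on a model.
\begin{enumerate}
\item[(a)] Let $E$ be compact with $a_E\geq0$, and put $\Delta=\Gamma+(a_E/h_E)H_V$. Then the divisor $(\Delta-E)|_E$ is effective.
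\item[(b)] Let $E_0,\dots,E_l$ be a path of compact curves. Contract compact $(-1)$-curves outside the path as long as possible. On the resulting model, let $\nu_k$ be the number of compact curves outside the path which meet $E_k$, and let $\mu_k=\mu_{E_k}$. Put $s_k=h_ka_{k+1}-h_{k+1}a_k$. If $0<k<l$ and $a_k\geq0$, then
\[
s_k-s_{k-1}\geq\frac{\nu_k}{2}+a_k\mu_k.
\]
\end{enumerate}
\end{lem}

\begin{proof}
With the notation of (a), $E$ has coefficient $1$ in $\Delta$, and $(K_V+\Delta)\cdot C=-(a_E/h_E)\mu_C\leq0$ for every compact $C$.

Let $T$ be a connected component of the union of the compact curves other than $E$, and suppose that $T$ contains no $(-1)$-curve. The part $\Delta_T$ of $\Delta$ supported on $T$ satisfies
\[
\Delta_T\cdot C\leq2-w_C-E\cdot C\leq0\qquad\text{for }C\subseteq T.
\]
So $\Delta_T\geq0$ by negativity. The same inequality then shows that the curve $C\subseteq T$ meeting $E$ has coefficient at least $1-1/w_C\geq\frac12$.

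The divisor $(\Delta-E)|_E$ is unchanged by blowing up. So (a) follows after contracting all the compact $(-1)$-curves other than $E$.

For (b) take $E=E_k$. The coefficients of $E_{k+1}$ and $E_{k-1}$ in $\Delta$ are $1-s_k/h_k$ and $1+s_{k-1}/h_k$. Hence
\[
-\frac{a_k\mu_k}{h_k}=(K_V+\Delta)\cdot E_k\geq-\frac{s_k-s_{k-1}}{h_k}+\frac{\nu_k}{2}.\qedhere
\]
\end{proof}

We call a compact curve $E$ \emph{central} if $h_E$ divides $h_C$ for every compact curve $C$ meeting $E$. This property is unchanged by blowing up a point, so it does not depend on the model containing $E$.

\begin{lem}\label{central}
Let $\Lambda$ be a $0$-divisor and $u>0$. Suppose $a(F,\Lambda)\geq uh_F$ for every compact curve $F$ on every model. Suppose that equality holds for a central curve $E$, and that $uh_E\leq1$. Then $a(F,\Lambda)\geq uh_E$ for all such $F$.
\end{lem}

\begin{proof}
Suppose $a_F<a_E$. Take a model containing $E$ and $F$, and contract the other compact $(-1)$-curves as long as possible. The coefficients of $E$ and $F$ in $\Lambda$ are non-negative, and $K_V$ is non-negative on the other compact curves. So $\Lambda$ is effective on this model, by negativity.

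Let $E=E_0,\dots,E_l=F$ be the path from $E$ to $F$. By \eqref{adj}, $a_{k-1}+a_{k+1}\geq w_ka_k\geq2a_k$ for $0<k<l$. Since $E$ is central, $a_1\geq uh_1\geq uh_0=a_0$. Therefore $a_l\geq a_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-surface}]
By Theorem \ref{main-global}, we may take a sequence of counterexamples with $\dim Z>0$. Replace each pair by its crepant terminal model. Then $X$ is smooth and $B$ has multiplicity less than $1$ at every point. For a compact curve $C$ on $X$ we have $\epsilon\leq a_C\leq1$, and $w_C\leq2/\epsilon$ by \eqref{adj}.

\medskip
\textbf{Case 1: the number of compact curves on $X$ is bounded} for almost all $i$.

Put $L=-nK_X-\rd{(n+1)B}$. For a compact curve $C$ we have
\[
L\cdot C=\bigl(nB-\rd{(n+1)B}\bigr)\cdot C.
\]
Apply Lemma \ref{round} to the coefficient of $C$. Apply it also to the coefficients of the other curves $C'$, each repeated $C'\cdot C$ times; their sum is at most $2$ by \eqref{adj}. By Lemma \ref{dioph} we find $n$, with $I\mid n$ and $\{-n\epsilon\}<\epsilon$, such that $L\cdot C>-1$ for all $C$ and almost all $i$. These numbers are integers. So $L$ is nef over $Z$, and hence free.

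The integral divisor $\rd{(n+1)B}$ has multiplicity at most $n$ everywhere. So the pair $(X,\rd{(n+1)B}/n)$ is canonical [KM, 4.5], and it is $\epsilon$-lc by \eqref{coeff}. Adding $\frac1nM$ for a general $M\in|L|$ gives an $(\epsilon,n)$-complement. This is a contradiction.

\medskip
\textbf{Case 2: the number of compact curves on $X$ tends to infinity.}

\emph{Step 1: a long path.}
By Theorem \ref{cartier}, $a(F,B)\geq t_0h_F$ for every compact curve $F$ on every model. So $h_C\leq1/t_0$ for the compact curves $C$ on $X$. Since $H_X\cdot C\leq0$, each of them meets at most $w_Ch_C$ others. This number is bounded, so the diameter of the tree tends to infinity.

Give the edge between $C$ and $C'$ the length $1/(h_Ch_{C'})$. Blowing up preserves distances in this metric. On $X$ every edge has length at least $t_0^2$. So $X$ has compact curves $P,Q,R$ such that $Q$ lies on the path from $P$ to $R$, at distance at least $\ell$ from both ends, where $\ell\to\infty$.

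Let $W\to X$ be a log resolution, and let $B_W$ be the crepant pullback of $B$. Let $t\geq t_0$ be the minimum of $a_C/h_C$ over the compact curves on $W$, attained at $E_0$. After exchanging $P$ and $R$ if necessary, the path $E_0,\dots,E_l=P$ on $W$ passes through $Q$.

\emph{Step 2: a central curve.}
Let $x_k$ be the distance from $E_0$ to $E_k$, and put $r_k=a_k/h_k$. Then
\[
r_{k+1}-r_k=s_k(x_{k+1}-x_k).
\]
We have $s_0\geq0$, and the $s_k$ are non-decreasing by Lemma \ref{convex}(b).

Let $k_0$ be the last index with $x_l-x_{k_0}\geq\ell/2$. Since $r_l\leq1$, we get $s_k\leq2/\ell<\epsilon/2$ for $k\leq k_0$. By \ref{convex}(b) again, $\nu_k=\mu_k=0$ for $1\leq k\leq k_0$. On the model of \ref{convex}(b) this means that
\[
h_{k-1}+h_{k+1}=w_kh_k\qquad(1\leq k\leq k_0).
\]
So $g=\gcd(h_0,h_1)$ divides $h_0,\dots,h_{k_0+1}$. In particular it divides $h_Q$. Hence $g\leq1/t_0$, and $g$ is constant for almost all $i$.

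Put $q_k=h_k/g$. Using the same recursion, choose integers $p_k$ with $p_{k+1}q_k-p_kq_{k+1}=1$ for $0\leq k\leq k_0$. Then
\[
\frac{p_k}{q_k}-\frac{p_0}{q_0}=g^2x_k.
\]
Consecutive fractions are Farey neighbours, so no integer lies strictly between them. Also $x_{k_0}\geq\ell/2-1\geq1$. So the least integer greater than $p_0/q_0$ equals $p_k/q_k$ for some $1\leq k\leq k_0$. For this $k$ we have $q_k=1$ and $g^2x_k\leq1$. Thus $E:=E_k$ is central, $h_E=g$, and
\begin{equation}\label{near}
\epsilon\leq a(E,B)\leq tg+\frac2\ell.
\end{equation}

\emph{Step 3: the index.}
Write $\Delta=B_W+tH_W=S+\Delta'$, where $S$ is the part with coefficient $1$. The coefficients of $\Delta'$ are less than $1$. The divisor $S$ is compact, and it is connected by \ref{convex}(b). For a component $C$ of $S$ we have
\[
(S-C)\cdot C+\Delta'\cdot C+t\mu_C=2,
\]
and $\Delta'|_C\geq0$ by \ref{convex}(a). So $S$ is a chain, and $\mu_C\leq2/t_0$. If $C$ is not an end of the chain, then $\Delta'|_C=0$ and $\mu_C=0$.

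Put $\eta=\epsilon t_0/8$. Apply Lemma \ref{round} at the two ends of $S$, and then Lemma \ref{dioph}. We obtain a multiple $n$ of $I$ with $\{-n\epsilon/g\}<\eta$ such that, for almost all $i$,
\[
\bigl(n\Delta'-\rd{(n+1)\Delta'}\bigr)\cdot C>-\tfrac12\qquad\text{for all }C\subseteq S.
\]
Note that $\{-n\epsilon\}<g\eta<\epsilon$, so \eqref{coeff} holds. Put $m=\lceil n\epsilon/g\rceil$ and $u=m/n$. Using \eqref{near}, we have for almost all $i$
\[
m<nt+2\eta<(n+1)t,\qquad\epsilon\leq ug\leq\epsilon+\tfrac1n\leq1.
\]

\emph{Step 4: the complement.}
We lift sections from $S$, following Shokurov's method [Sh1]. Put
\[
L=-n(K_W+S)-\rd{(n+1)\Delta'}+mH_W.
\]
For $C\subseteq S$ we have
\[
L\cdot C=\bigl(n\Delta'-\rd{(n+1)\Delta'}\bigr)\cdot C+(nt-m)\mu_C>-1.
\]
So $L|_S$ is nef on a chain of rational curves, and hence free. Moreover
\[
L-S\sim_\R K_W+\{(n+1)\Delta'\}+\bigl((n+1)t-m\bigr)(-H_W)\quad\text{over }Z,
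\]
and $-H_W$ is free over $Z$. So $R^1f_*\OO_W(L-S)$ is torsion free, by Koll\'ar's theorem in the form [F1, Theorem 6.3]. Since $S$ maps to $z$, every section of $L|_S$ lifts to $W$. Thus a general $M\in|L|$ is disjoint from $S$. Define
\[
\Lambda=S+\frac1n\bigl(\rd{(n+1)\Delta'}+M\bigr)-uH_W.
\]
Then $n(K_W+\Lambda)\sim0$.

We check that $n\Lambda\geq\rd{(n+1)B_W}$. Away from $S$ this follows from $m\leq(n+1)t$. At $C\subseteq S$ the coefficient of $B_W$ is $1-th_C$, and
\[
\rd{(n+1)(1-th_C)}=n+1-\lceil(n+1)th_C\rceil\leq n-mh_C
\]
because $m<(n+1)t$.

\emph{Step 5: the singularities.}
Away from the fibre over $z$, the system $|L|$ is free. This is clear in the birational case. In the fibration case it holds because $|L|$ is non-empty and the fibres are $\PP^1$. So by \eqref{coeff} the non-compact coefficients of $\Lambda$ are at most $1-\epsilon$. After shrinking $Z$, the pair is therefore $\epsilon$-lc away from the fibre over $z$.

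Take a log resolution $W'\to W$ of $\Lambda$ which is an isomorphism near $S$. The ratio $a(C,\Lambda)/h_C$ equals $u$ on $S$, and it is at least $u$ on the compact curves meeting $S$. Apply \ref{convex}(b) inductively along the paths leaving $S$. It shows that the ratio is at least $u$ on all compact curves of $W'$. So $\Lambda+uH_W$ is sub-lc. That is, $a(F,\Lambda)\geq uh_F$ for every compact curve $F$ on every model.

By \eqref{near}, the coefficient of $E$ in $\Delta$ is at least $1-2/\ell$. So for almost all $i$ its coefficient in $\Lambda+uH_W$ is $1$, which means that $a(E,\Lambda)=ug$. Lemma \ref{central} now gives $a(F,\Lambda)\geq ug\geq\epsilon$ for all $F$ over $z$. The pushdown of $\Lambda$ to $X$ is therefore an $(\epsilon,n)$-complement. This is a contradiction.
\end{proof}

\section{Klt complements in higher dimensions}

\subsection{General complements}

We assume that $Z$ is affine. For a klt pair $(X,B)$ and $n\geq2$, let $\mathcal C_n$ be the set of $\Q$-divisors $\Lambda$ on $X$ with
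\[
n(K_X+\Lambda)\sim0\qquad\text{and}\qquad n\Lambda\geq\rd{(n+1)B}.
\]
Its members are the divisors $\frac1n\Div\phi-K_X$, where $\phi$ is a non-zero section of $L_n=-nK_X-\rd{(n+1)B}$. Let $w\in Z$ be any closed point. After clearing denominators, an $n$-complement over $w$ agrees near the fibre over $w$ with a member of $\mathcal C_n$.

By the \emph{image} of a divisor over $X$ we mean the image in $Z$ of its centre.

\begin{lem}\label{general}
If $\mathcal C_n\neq\emptyset$, then it has a member $\Lambda$ with the following properties.
\begin{enumerate}
\item[(a)] If $(X,\Lambda)$ is not lc over $z$, then there is a divisor $E$, whose image contains $z$, with $a(E,\Lambda')<0$ for all $\Lambda'\in\mathcal C_n$.
\item[(b)] If $(X,\Lambda)$ is lc over $z$, then each of its lc places $E$ whose image contains $z$ has $a(E,\Lambda')\leq0$ for all $\Lambda'\in\mathcal C_n$.
\end{enumerate}
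\end{lem}

\begin{proof}
Let $\phi_1,\dots,\phi_s$ generate $H^0(X,L_n)$ over $\OO(Z)$. Take a log resolution $W$ of $X$ and of this linear system, and put $\Phi=\frac1n\min_k\Div_W\phi_k-K_W$. The crepant pullback of every member of $\mathcal C_n$ is at least $\Phi$. Let $\Lambda$ be given by a general linear combination of the $\phi_k$. Its crepant pullback is $\Phi+\frac1nM$, where $M$ is a general member of a free system. So $(X,\Lambda)$ is lc over $z$ exactly when $(W,\Phi)$ is sub-lc there, and in that case they have the same lc places.
\end{proof}

\begin{lem}[A common index]\label{common}
Take at most $d+1$ klt $0$-pairs $(X_j/Z_j\ni z_j,B_j)$ of Fano type, each of dimension at most $d$. Then they all have $n$-complements for one $n\leq N_{\rm lc}(d(d+1),I)$ with $I\mid n$.
\end{lem}

\begin{proof}
Apply Theorem \ref{lc} to the product of the pairs over $\prod Z_j$. The space of sections of $L_n$ on the product is the tensor product of the spaces for the factors. In particular none of these is zero. Suppose the $j$-th factor has no $n$-complement, and take $E$ from Lemma \ref{general}(a). The product of $E$ with the other factors has negative log discrepancy for every section on the product. This is a contradiction.
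\end{proof}

\begin{lem}\label{section}
There is a natural number $p=p(d,\epsilon)$ with the following property. Let $(X/Z,B)$ be an $\epsilon$-lc $0$-pair of Fano type and of dimension $d$, and let $V\subsetneq Z$ be a closed subvariety. Then there is a non-zero $h\in\OO(Z)$, vanishing on $V$, such that $(X,B+\frac1pf^*\Div h)$ is klt over the generic point of $V$.
\end{lem}

\begin{proof}
Fix a log resolution of $(X,B)$ and of the ideal $I_V\OO_X$. Cut $Z$ by $\dim V$ general hyperplanes to obtain $Z'$, and take $w\in Z'\cap V$. Over $Z'$ we get an $\epsilon$-lc Fano type pair, together with a log resolution. The ideal $I_V$ restricts to $\mathfrak m_w$ near $w$.

Let $E$ be a divisor on the resolution with image $V$. It cuts out divisors over $w$ with the same log discrepancy and the same order of the ideal. So Theorem \ref{cartier} gives $t_0\ord_EI_V\leq a(E,B)$. Take $p>1/t_0$, and let $h$ be a general linear combination of generators of $I_V$.
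\end{proof}

\subsection{Flags of lc centres}\label{s-flags}

Let $(X/Z\ni z,B)$ be an $\epsilon$-lc $0$-pair of Fano type and of dimension $d$.

\begin{defn}
Let $V\subsetneq Z$ be a closed subvariety. A \emph{stage of level $N$} at $V$ is a triple $(U,H,\Gamma)$ such that:
\begin{description}
\item[$\diamond$] $U\subseteq Z$ is open and meets $V$;
\item[$\diamond$] $H=f^*\Div h$, where $0\neq h\in\OO(Z)$ vanishes on $V$, and $(X,B+\frac1pH)$ is klt over $U$;
\item[$\diamond$] over $U$ we have $\Gamma\geq B_{[N]}$, and $(X,\Gamma+\frac1pH)$ is an lc $0$-pair.
\end{description}
\end{defn}

By Lemma \ref{section}, every $V$ has a stage with $\Gamma=B$. Such a stage has every level.

Suppose we are given $V_0\subseteq\dots\subseteq V_j$, with a stage $(U_k,H_k,\Gamma_k)$ at each $V_k$. All the $U_k$ contain the generic point of $V_j$. Over $\bigcap U_k$, the common lc places of the pairs $(X,\Gamma_k)$ are the lc places of their average, which is an lc $0$-pair.

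For an lc $0$-pair, the intersection of the images of two lc places is a union of such images; see [K, \S4.4] or [F2, Theorem 6.3.11]. Consider $Z$, together with those images of common lc places which contain $V_j$. It follows that this collection has a smallest member. We call it the \emph{successor} of the given stages. It contains $V_j$ strictly, because $(X,\Gamma_j+\frac1pH_j)$ is lc and $H_j$ contains the preimage of $V_j$.

\begin{defn}
A \emph{flag of level $N$} is a chain $\{z\}=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_r=Z$, with stages of level $N$ at $V_0,\dots,V_{r-1}$, such that each $V_{j+1}$ is the successor of the stages at $V_0,\dots,V_j$. Its \emph{type} is $(\dim V_0,\dots,\dim V_r)$. Types are ordered lexicographically.
\end{defn}

Any initial part $V_0,\dots,V_j$ of such a chain, with its stages at $V_0,\dots,V_{j-1}$, can be completed to a flag. Indeed, if $V_j\neq Z$, take a stage at $V_j$ with $\Gamma=B$; the successor is then $Z$. In particular flags of every level exist.

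\begin{proof}[Proof of Theorem \ref{main-weak}]
Take a sequence of counterexamples.

\emph{Step 1: the level.}
There are finitely many possible types. So the least type of a flag of level $N$ takes one value $\theta(N)$ for almost all $i$. A flag of level $N+1$ also has level $N$, so $\theta$ is non-decreasing. Choose $N_0$ such that $\theta(N)=\theta(N_0)$ for all $N\geq N_0$.

Let $F$ be a general fibre of $f$, and put $B_F=B|_F$. We choose $F$ so that, for all $n\leq i$, the restriction map
\[
H^0(X,L_n)\longrightarrow H^0\bigl(F,-nK_F-\rd{(n+1)B_F}\bigr)
\]
is surjective. If $\dim F>0$, let $q$ be the number given by Corollary \ref{horizontal} for the sequence $(F,B_F)$. Otherwise put $q=1$, and ignore $F$ below. Set
\[
I'=I\,p\,q\,N_0!\,,\qquad N=N_{\rm lc}(d(d+1),I')+1.
\]
Now fix one $i\geq N$ for which the least types at levels $N_0$ and $N$ agree, and for which Corollary \ref{horizontal} provides a pair $(F,\Theta)$ with this $N$.

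Choose a flag of level $N$ and of least type, with chain $V_0,\dots,V_r$ and stages $(U_j,H_j,\Gamma_j)$. For $0<l<r$, choose a common lc place $E_l$ of $\Gamma_0,\dots,\Gamma_{l-1}$ with image $V_l$.

\emph{Step 2: the index.}
For $j<r$ choose a closed point $z_j\in V_j\cap U_j$; thus $z_0=z$. For a small $s>0$ put
\[
\Psi_j=(1-s)\Gamma_j+sB+\tfrac1pH_j.
\]
Over $U_j$, the pair $(X,\Psi_j)$ is a klt $0$-pair, and $\Psi_j\geq B_{[N]}+\frac1pH_j$. For $j<l<r$ the image of $E_l$ contains $z_j$. Moreover $\ord_{E_l}H_j=0$, since $E_l$ is an lc place of $\Gamma_j$ and $\Gamma_j+\frac1pH_j$ is lc. Hence
\[
a(E_l,\Psi_j)=s\,a(E_l,B)<\frac1N.
\]
Extract those $E_l$, $l>j$, which are exceptional. This gives a crepant model of $(X,\Psi_j)$ which is of Fano type over $U_j$.

Apply Lemma \ref{common}, with $I'$ in place of $I$, to these $r\leq d$ models over the points $z_j$ and to $(F,\Theta)$. We obtain a common index $n<N$ divisible by $I'$. Push the $j$-th complement down to $X$, and write it as $\Gamma_j'+\frac1pH_j$ over a neighbourhood $U_j'\subseteq U_j$ of $z_j$.

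The divisor $\frac npH_j$ is integral and principal. So by \eqref{low},
\[
n(K_X+\Gamma_j')\sim0,\qquad n\Gamma_j'\geq\rd{(n+1)B_{[N]}}=\rd{(n+1)B},\qquad\Gamma_j'\geq B_{[N_0]}.
\]
Thus $\Gamma_j'$ is an $n$-complement of $(X,B)$ over $z_j$, and $(U_j',H_j,\Gamma_j')$ is a stage of level $N_0$ at $V_j$. A coefficient greater than $1-\frac1N$ is rounded to $1$ in an $n$-complement. So for $l>j$, the divisor $E_l$ is an lc place of $(X,\Gamma_j')$.

\emph{Step 3: the chain has not changed.}
We claim that $V_0,\dots,V_r$ is also a flag for the new stages. Suppose not. Take the first $j$ such that the successor $V'$ of the new stages at $V_0,\dots,V_j$ differs from $V_{j+1}$.

Either $V_{j+1}=Z$, or $V_{j+1}$ is the image of $E_{j+1}$, which is a common lc place of $\Gamma_0',\dots,\Gamma_j'$. In both cases $V'\subsetneq V_{j+1}$. Complete $V_0,\dots,V_j,V'$ to a flag of level $N_0$. Its type is smaller than the least type at level $N$. This contradicts the choice of $N_0$ and $i$.

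\emph{Step 4: the general complement is klt.}
The $n$-complement of $(F,\Theta)$ is klt by Corollary \ref{horizontal}. By \eqref{low} it is an $n$-complement of $(F,B_F)$. If $\dim Z=0$, this is already a contradiction. Otherwise it extends to a member of $\mathcal C_n$, and this member is klt near $F$ by inversion of adjunction.

Let $\Lambda$ be as in Lemma \ref{general}. It is lc over $z$, because $\Gamma_0'$ is. Suppose it has an lc place $E$ whose image $V$ contains $z$. Suppose also that $V\supseteq V_j$ for some $j<r$. Then $E$ is an lc place of each of $\Gamma_0',\dots,\Gamma_j'$, by \ref{general}(b). So $V\supseteq V_{j+1}$ by Step 3.

By induction we get $V=Z$. This is impossible if $f$ is birational. If $\dim F>0$, it contradicts \ref{general}(b), since $\mathcal C_n$ has a member which is klt near $F$.

So $\Lambda$ is a klt $n$-complement over $z$, with $I\mid n$ and $n\leq i$. This contradiction proves the theorem.
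\end{proof}

\subsection{Examples and the remaining cases}

The first example is standard. It shows that our theorems cannot hold with a single index.

\begin{exa}
Let $B=\frac1{n+1}(P_1+\dots+P_{2n+1})$ on $\PP^1$, with distinct points $P_j$. This is a $\frac12$-lc log Fano pair. It has no $n$-complement, because $\deg\rd{(n+1)B}>2n$.
\end{exa}

In [B1] both conjectures also have a variant ``in codimension $2$'', where only exceptional divisors are required to have large log discrepancy. We have not treated this variant. As stated for lc WLF pairs it fails in dimension $3$. The construction below is of the kind used by Gongyo [G].

\begin{exa}
Let $S$ be the blow-up of $\PP^2$ at nine very general points, and let $C$ be the transform of the cubic through them. Then $C$ is nef and $|-mK_S|=\{mC\}$ for all $m>0$. Let $\pi\colon X=\PP_S(\OO\oplus A)\to S$, with $A$ ample. Let $S_0$ be the negative section and $S_\infty$ a positive one.

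The pair $(X,S_0)$ is $1$-lc in codimension $2$, and $-(K_X+S_0)\sim S_\infty+\pi^*C$ is nef and big. With the usual convention, a complement keeps the reduced part of the boundary, so it has the form $S_0+D$. Then $D|_{S_0}=C$. By adjunction $(X,S_0+D)$ is not plt, so some exceptional divisor has log discrepancy $0$.
\end{exa}

\begin{rem}\label{open}
Our methods do not give Conjecture \ref{strong} when $\dim X\geq3$ and $\dim Z>0$. In that range Theorem \ref{main-weak} keeps the log discrepancies above a positive constant, but not above the original $\epsilon$.

The missing statement contains part of Shokurov's index conjecture (compare [CH]). Indeed, suppose $X=Z$ is $\epsilon$-lc, and some divisor with centre $z$ has log discrepancy exactly $\epsilon$. Then an $(\epsilon,n)$-complement of $K_X$ cannot pass through $z$, so $nK_X$ is Cartier at $z$.
\end{rem}

\section{List of notation and terminology}

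\begin{tabular}{lp{10.5cm}}
$\{x\}$, $\|x\|$ & The fractional part of $x$, and its distance to $\Z$.\\
$a(E,B)$ & The log discrepancy of $(X,B)$ at $E$.\\
WLF & Weak log Fano: lc, with $-(K_X+B)$ nef and big over $Z$.\\
Fano type & $-(K_X+\Delta)$ is ample over $Z$ for some klt pair $(X,\Delta)$.\\
$0$-pair & A pair with $K_X+B\sim_\R0$ over $Z$.\\
$B_{[N]}$ & The maximum of $\rd{mB}/m$ over $m\leq N$.\\
\end{tabular}

\section{References}

\begin{description}
\item[{[A]}] V. Alexeev; \emph{Two two-dimensional terminations.} Duke Math. J. 69 (1993).
\item[{[Am]}] F. Ambro; \emph{On toric Fano fibrations.} Preprint, 2022.
\item[{[Ar]}] M. Artin; \emph{On isolated rational singularities of surfaces.} Amer. J. Math. 88 (1966).
\item[{[B1]}] C. Birkar; \emph{Boundedness of $\epsilon$-log canonical complements on surfaces.} arXiv:math/0409254.
\item[{[B2]}] C. Birkar; \emph{Anti-pluricanonical systems on Fano varieties.} Ann. of Math. 190 (2019).
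\item[{[B3]}] C. Birkar; \emph{Singularities of linear systems and boundedness of Fano varieties.} Ann. of Math. 193 (2021).
\item[{[B4]}] C. Birkar; \emph{Singularities on Fano fibrations and beyond.} arXiv:2305.18770.
\item[{[BCHM]}] C. Birkar, P. Cascini, C. Hacon, J. McKernan; \emph{Existence of minimal models for varieties of log general type.} J. Amer. Math. Soc. 23 (2010).
\item[{[C]}] B. Chen; \emph{Boundedness of klt complements on Fano fibrations over surfaces.} arXiv:2403.01154.
\item[{[CH]}] G. Chen, J. Han; \emph{Boundedness of $(\epsilon,n)$-complements for surfaces.} Adv. Math. 383 (2021).
\item[{[CHHX]}] G. Chen, J. Han, Y. He, L. Xie; \emph{Boundedness of complements for generalized pairs.} arXiv:2501.03739.
\item[{[CX]}] G. Chen, Q. Xue; \emph{Boundedness of $(\epsilon,n)$-complements for projective generalized pairs of Fano type.} arXiv:2008.07121.
\item[{[FM]}] S. Filipazzi, J. Moraga; \emph{Strong $(\delta,n)$-complements for semi-stable morphisms.} Doc. Math. 25 (2020).
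\item[{[F1]}] O. Fujino; \emph{Fundamental theorems for the log minimal model program.} Publ. Res. Inst. Math. Sci. 47 (2011).
\item[{[F2]}] O. Fujino; \emph{Foundations of the minimal model program.} MSJ Memoirs 35, 2017.
\item[{[G]}] Y. Gongyo; \emph{On weak Fano varieties with log canonical singularities.} J. Reine Angew. Math. 665 (2012).
\item[{[HLS]}] J. Han, J. Liu, V.V. Shokurov; \emph{ACC for minimal log discrepancies of exceptional singularities.} Peking Math. J.
\item[{[HK]}] Y. Hu, S. Keel; \emph{Mori dream spaces and GIT.} Michigan Math. J. 48 (2000).
\item[{[K]}] J. Koll\'ar; \emph{Singularities of the minimal model program.} Cambridge University Press, 2013.
\item[{[KM]}] J. Koll\'ar, S. Mori; \emph{Birational geometry of algebraic varieties.} Cambridge University Press, 1998.
\item[{[L]}] J. Lipman; \emph{Rational singularities, with applications to algebraic surfaces and unique factorization.} Publ. Math. IH\'ES 36 (1969).
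\item[{[O1]}] OpenAI; \emph{Bounded klt complements for Fano contractions.} Preprint, September 2026, github.com/openai/math.
\item[{[O2]}] OpenAI; \emph{Uniform Cartier sections for Fano type contractions.} Preprint, September 2026, github.com/openai/math.
\item[{[PSh]}] Yu. Prokhorov, V.V. Shokurov; \emph{Towards the second main theorem on complements.} J. Algebraic Geom. 18 (2009).
\item[{[Sh1]}] V.V. Shokurov; \emph{Three-dimensional log flips.} Russian Acad. Sci. Izv. Math. 40 (1993).
\item[{[Sh2]}] V.V. Shokurov; \emph{Complements on surfaces.} J. Math. Sci. 102 (2000).
\item[{[Sh3]}] V.V. Shokurov; \emph{Existence and boundedness of $n$-complements.} arXiv:2012.06495.
\end{description}

\end{document}
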